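\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\title{Symmetric differentials and approximate subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\P{\mathbf{P}}
\def\vol{\operatorname{vol}}
\def\dbar{\overline{\partial}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle

A symmetric differential on a compact K\"ahler manifold $X$ is a section of
$S^i\Omega^1_X$ with $i>0$. Esnault's question is whether a nonzero one
exists whenever $\pi_1X$ is infinite. Brunebarbe, Klingler and Totaro showed
that it does when $\pi_1X$ has a linear representation with infinite image
\cite{BKT}. That hypothesis is now known to be a real restriction
\cite{HuWu}, and their tools, Hodge theory and harmonic maps to buildings,
have nothing to work on without it.

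We give a method for surfaces that needs no representation of infinite
image. It can detect symmetric differentials from the finite quotients of
$\pi_1X$ alone, and it gives the largest possible supply of them.

\begin{theorem}
\label{main}
Let $X$ be a compact K\"ahler surface. Suppose that some subgroup of finite
index in $\pi_1X$ has either
\begin{itemize}
\item[(a)] finite simple quotients of arbitrarily large order, or
\item[(b)] an infinite torsion quotient whose finite subgroups have bounded
order.
\end{itemize}
Then $X$ has a nonzero symmetric differential. If $X$ is of general type,
and the quotients in case (a) are nonabelian, then $\Omega^1_X$ is big.
\end{theorem}

This comes from a restriction on all quotients of $\pi_1X$ at once. A
{\it $K$-approximate subgroup} of a group is a finite set $H=H^{-1}$
containing the identity such that $H\cdot H$ is covered by $K$ left
translates of $H$.

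\begin{theorem}
\label{approx}
Let $X$ be a smooth projective surface of general type whose cotangent bundle
is not big. Then there is a constant $K$ with the following property. For
every quotient $G$ of $\pi_1X$, finite or infinite, and every real number $N$
with $1\leq N\leq |G|$, the group $G$ contains a $K$-approximate subgroup $H$
with $N/K\leq |H|\leq KN$.
\end{theorem}

In higher dimensions the method gives a weaker conclusion, but with no
assumption on the structure of the group. Say that $\pi_1X$ is
{\it generically large} if some point of the universal cover lies on no
compact subvariety of positive dimension.

\begin{theorem}
\label{growth}
Let $X$ be a smooth projective variety of dimension $n>0$ with generically
large fundamental group. Suppose that
$h^0(X,S^k\Omega^1_X\otimes L)=O(k^{n-1})$ for every ample line bundle $L$.
Then $\pi_1X$ is virtually nilpotent, and so $X$ has a nonzero symmetric
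differential.
\end{theorem}

Thus, unless $X$ has a symmetric differential, its twisted symmetric
differentials outgrow those of an abelian variety.

\begin{remark}
(1) We do not settle Esnault's question, even for surfaces. For example,
Theorem \ref{main} says nothing about a residually finite group whose
profinite completion is a pro-$p$ group, unless it has a quotient as in (b).

(2) Theorem \ref{main} contains the case of surfaces in \cite{BKT}. A
finitely generated linear group over any field is either virtually solvable
or satisfies (a) with nonabelian quotients, by strong approximation
\cite[Window 9]{LS}, \cite{LL}. An infinite virtually solvable quotient gives
a holomorphic 1-form on a finite covering. Condition (a) is much weaker than
linearity, since the simple groups may be alternating or of unbounded rank.
Condition (b) covers Tarski monsters, which have no nontrivial finite
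quotient.

(3) By Bogomolov, a surface of general type with $c_1^2>c_2$ has big
cotangent bundle \cite{Bogomolov}. Our theorems assume nothing about Chern
numbers. Theorem \ref{approx} is not vacuous: a smooth ample surface in an
abelian threefold has $c_1^2=c_2$, its cotangent bundle is not big, and its
fundamental group is $\Z^6$. The general type hypothesis is needed, as the
product of $\P^1$ with a curve of genus 2 shows.

(4) For arbitrary infinite fundamental groups, Brunebarbe and Campana found
sections of $S^i\Omega^p_X$ for some $i,p>0$ \cite{BC}. The recent proof of
Campana's abelianity conjecture \cite{Abel} produces a Bogomolov sheaf in some
$\Omega^p_X$ if $\pi_1X$ is not virtually abelian. Neither result gives $p=1$.
Symmetric differentials on surfaces not of general type are studied in
\cite{HP}.

(5) The proof of Theorem \ref{approx} runs as follows. Let $U\to X$ be the
covering with group $G$. The diagonal of $(U\times U)/G$ is a copy of $X$, and
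the leading term of a section that vanishes along it is a twisted symmetric
differential. Sections that vanish there to high order are small on a region
which is in effect a finite subset $A$ of $G$, and $|A|$ counts the leading
terms of lower order. If $\Omega^1_X$ is not big, then products of leading
terms are almost independent (Lemma \ref{product}). On $(U\times U\times U)/G$,
this forces $g^{-1}h\in A$ for a positive proportion of the pairs
$g,h\in A$.

The use of $L^2$ sections on a covering in which a given subvariety stays
compact is due to Napier and Ramachandran \cite{NR}, following Nori
\cite{Nori}. The covering $(U\times U)/G$, together with negative potentials
whose supports have controlled volume, is used in \cite{Abel} for a different
purpose. The envelopes in section \ref{sectenv} are those of Berman
\cite{Berman} and of Ross and Witt Nystr\"om \cite{RWN}. The new ingredients
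are Lemma \ref{product} and the passage to approximate subgroups.
\end{remark}

Convention: Varieties and coverings are connected. The letters $c$ and $C$
denote positive constants, which may change from line to line. They never
depend on the covering.

\section{Vanishing along a submanifold of a covering}
\label{sectenv}

Let $M$ be a smooth projective variety of dimension $d$, and let $M'\to M$ be
a covering, finite or infinite. Let $S\subset M'$ be a connected compact
submanifold of codimension $e>0$ which maps isomorphically onto a fixed
submanifold of $M$. We attach to $S$ an increasing family of regions $D_t$ in
$M'$, whose volumes count the conditions imposed by vanishing along $S$.

Let $L$ be a very ample line bundle on $M$ with a metric of positive curvature
$\omega$. Scale distances so that balls of radius 3 lie in coordinate charts of
$M$, and write $N_R(A)$ for the $R$-neighborhood of a set $A\subset M'$. A
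function $\varphi$ is {\it $\omega$-psh} if it is quasi-plurisubharmonic and
$\omega+i\partial\dbar\varphi\geq 0$. The {\it Bergman function} of a closed
space of $L^2$ holomorphic sections is the supremum of $|s|^2$ over its unit
ball. Its integral is the dimension of the space.

After replacing $L$ by a power, the following standard consequences of
H\"ormander's estimate hold on every covering \cite[Chapter 5]{Demailly}.
\begin{itemize}
\item[(H1)] If $\varphi$ is $\omega$-psh and $g$ is a $\dbar$-closed
$(0,1)$-form with values in $L^{2j}$, then $\dbar v=g$ has a solution with
$\int |v|^2e^{-j\varphi}\leq (C/j)\int |g|^2e^{-j\varphi}$.
\item[(H2)] The Bergman function of the space of all $L^2$ sections of $L^j$
lies between $cj^d$ and $Cj^d$.
\item[(H3)] If $\varphi\leq 0$ and $2\varphi$ is $\omega$-psh, then for every
point $p$ there is a section $s$ of $L$ with $|s(p)|=1$ and
$\int|s|^2e^{-\varphi}\leq C\int_{B(p,1)}e^{-\varphi}$.
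\end{itemize}

Say that $\varphi$ has {\it order $t$} if
$\varphi\leq t\log \operatorname{dist}(\cdot,S)^2+O(1)$ near $S$. For
$t\geq 1$, let $u_t$ be the upper envelope of the $\omega$-psh functions
$\varphi\leq 0$ of order $t$. It is again such a function, by the Schwarz
lemma. If there are none, put $u_t=-\infty$. Define
$$D_t=\{u_t<-1\}.$$
These open sets contain $S$ and increase with $t$.

Let $r(j,k)$ be the codimension, among the $L^2$ sections of $L^j$ on $M'$, of
those that vanish to order at least $k$ along $S$. Taking leading terms gives
\begin{equation}
\label{leading}
r(j,k)\leq \sum_{0\leq a<k}h^0(S,S^aN_S^*\otimes L^j).
\end{equation}
Also $r(j,k)\leq r(j',k)$ for $j\leq j'$, as one sees by multiplying with a
section of $L^{j'-j}$ on $M$ that is not identically zero on $S$.

\begin{lemma}
\label{spread}
For every $R>0$ there is a constant $C=C(R)$ such that, if $D_{Ct}\neq M'$,
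then some $\omega$-psh function $\varphi\leq 0$ of order $t$ vanishes on
$N_R(M'\setminus D_{Ct})$. In particular, $N_R(D_t)\subset D_{Ct}$.
\end{lemma}

\begin{proof}
Put $u=u_{Ct}$ and $E=\{u\geq -1\}$, with $C$ to be chosen. Since $u\leq 0$,
the mean value inequality along a chain of balls bounds the $L^1$ norm of $u$
on $B(q,R+3)$ for all $q\in E$, in terms of $R$. By the uniform form of Skoda's
integrability theorem, there is a constant $C_1\geq 2$, depending only on $R$,
such that $\int_{B(p,1)}e^{-u/C_1}\leq C_1$ for all $p\in N_{R+1}(E)$.

Apply (H3) to $u/C_1$. The resulting sections have bounded $L^2$ norm and
vanish to order at least $k=Ct/C_1-e$ along $S$. Let $\psi$ be the logarithm of
the Bergman function of the sections of $L$ that vanish to this order, shifted
by a constant so that $\psi\leq 0$. Then $\psi$ is $\omega$-psh of order $k$,
and $\psi\geq -C_2$ on $N_{R+1}(E)$, where $C_2\geq 1$ depends only on $R$.

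Choose a smooth function $0\leq\chi\leq 1$ with uniformly bounded Hessian,
equal to 0 on $N_R(E)$ and to 1 outside $N_{R+1/2}(E)$. Choose
$0<\delta\leq 1$ so that $-\delta\chi$ is $\omega$-psh. Define
$$\varphi=\max\Bigl(\frac{\delta\psi}{2C_2},\,-\delta\chi\Bigr)
\text{ on }N_{R+1}(E),\qquad
\varphi=\frac{\delta\psi}{2C_2}\text{ elsewhere.}$$
The two formulas agree outside $N_{R+1/2}(E)$. So $\varphi$ is $\omega$-psh,
and it vanishes on $N_R(E)$. Its order $\delta k/2C_2$ is at least $t$ if $C$
is large.
\end{proof}

\begin{lemma}
\label{count}
There is an integer $j_0$ such that the following hold for all $j\geq j_0$.

(1) $\vol(D_t)\leq Cj^{-d}\,r(j,jt)$.

(2) If $\varphi\leq 0$ is $\omega$-psh of order $t$ and vanishes outside a set
$A$, then $r(2j,jt-e)\leq Cj^d\vol(N_1(A))$.
\end{lemma}

\begin{proof}
(1) Let $s$ be a section of $L^j$ of norm 1 that vanishes to order at least
$jt$ along $S$. By (H2), the function $j^{-1}\log(|s|^2/Cj^d)$ is at most
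$u_t$. Hence
\begin{equation}
\label{small}
|s|^2\leq Cj^de^{-j}\quad\text{on }D_t.
\end{equation}
For large $j$, it follows from (H2) that the Bergman function of the orthogonal
complement of these sections is at least $cj^d/2$ on $D_t$. Its integral is
$r(j,jt)$.

(2) Choose $0\leq\chi\leq 1$ with bounded gradient, equal to 1 near
$\overline{A}$ and supported in $N_1(A)$. Let $s$ be an $L^2$ section of
$L^{2j}$. The form $s\,\dbar\chi$ is supported where $\varphi=0$. So (H1) gives
$v$ with $\dbar v=s\,\dbar\chi$ and
$$\|v\|^2\leq\int|v|^2e^{-j\varphi}\leq (C/j)\|s\|^2.$$
The section $(1-\chi)s+v$ is holomorphic and equals $v$ near $S$. Therefore it
vanishes to order at least $jt-e$ along $S$. If $s$ is orthogonal to all
sections with that property, then
$$\int(1-\chi)|s|^2\leq \|v\|\,\|s\|\leq \tfrac12\|s\|^2$$
for large $j$. Thus $\|s\|^2\leq 2\int\chi|s|^2$. Sum over an orthonormal basis
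of the orthogonal complement, and use (H2).
\end{proof}

By (\ref{leading}) and Lemma \ref{count}(1), the volume of $D_t$ has a finite
bound that depends on $t$ but not on the covering. Since
$N_1(D_t)\subset D_{Ct}$, the set $D_t$ is relatively compact.

\begin{lemma}
\label{doubling}
There is a number $t_0$ such that, for $t\geq t_0$, we have
$\vol(D_{2t})\leq C\vol(D_t)$, and either $D_t=M'$ or $\vol(D_t)\geq ct$.
\end{lemma}

\begin{proof}
We may assume that $D_t\neq M'$. Lemma \ref{spread} gives a function $\varphi$
of order $t/C_1$ which vanishes outside a set $A$ with $N_1(A)\subset D_t$.
Fix an integer $m$ with $m/C_1\geq 3$. For $t\geq e$, Lemma \ref{count} gives
$$\vol(D_{2t})\leq C\,r(j_0,2j_0t)\leq C\,r(2mj_0,\,mj_0t/C_1-e)
\leq C\vol(D_t).$$

Next, $\varphi$ has compact support in $D_t$. By Stokes's theorem,
$$\int_{D_t}(\omega+i\partial\dbar\varphi)\wedge\omega^{d-1}
=\int_{D_t}\omega^d.$$
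The set $D_t$ contains a unit ball centered on $S$. By Lelong's inequality on
that ball, the left side is at least $ct$.
\end{proof}

\section{Products of symmetric differentials}
\label{sectalg}

In this section $X$ is a smooth projective surface of general type,
$\Omega^1_X$ is not big, and $L$ is very ample. Let $P=P(\Omega^1_X)$ be the
bundle of hyperplanes in $\Omega^1_X$, and let $\xi$ be the class of $O(1)$.
Thus $\xi$ is not big, and
$$H^0(P,a\xi+bL)=H^0(X,S^a\Omega^1_X\otimes L^b).$$
We omit pullbacks from the notation. It is essential that the constants below
do not depend on $a$.

\begin{lemma}
\label{product}
Let $a\geq 0$ and $b\geq 1$, and let $V$ be a subspace of
$H^0(X,S^a\Omega^1_X\otimes L^b)$ with $\dim V>C_0b^2$, where $C_0$ depends only
on $X$ and $L$. Put $V_1=V\cdot H^0(X,L)$. Then $a>0$, and for all large $m$,
the products of $m$ elements of $V_1$ in the first factor and $m$ elements of
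$V_1$ in the second span a subspace of
$$H^0(X,S^{ma}\Omega^1_X\otimes S^{ma}\Omega^1_X\otimes L^{2m(b+1)})$$
of dimension at least $c\,m^4(\dim V)^2$. Here $c>0$ depends only on $X$, $L$
and $b$.
\end{lemma}

The proof uses a bound on how far sections of $a\xi+bL$ can move in the
direction of $X$.

\begin{lemma}
\label{width}
Let $a,b\geq 0$, and let $W$ be a nef $\mathbf{Q}$-divisor on $X$. If
$a\xi+bL-W$ is pseudoeffective, then $W\cdot L\leq Cb$.
\end{lemma}

\begin{proof}
Choose a rational $\delta>0$ such that $K_X-3\delta L$ is big. We first show
that there is an integer $\mu>0$ such that $\xi+W-\delta L$ is big whenever $W$
is nef and $W\cdot L\geq\mu$. This is Bogomolov's Riemann--Roch argument. For
$D=W-\delta L$, we have
$$(\xi+D)^3=\xi^3+3K_X\cdot D+3D^2\geq 3\delta\,W\cdot L-C,$$
which is positive if $\mu$ is large. The group $H^2(X,S^m\Omega^1_X(mD))$ is
dual to $H^0(X,S^mT_X(K_X-mD))$. Since $T_X$ embeds in a direct sum of copies
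of a fixed power of $L$, this group vanishes for large $m$ once $D\cdot L$ is
large. So $h^0\geq\chi$ grows like $m^3$, as claimed.

Now let $W$ be as in the lemma, with $W\cdot L>0$, and put
$\lambda=\mu/(W\cdot L)$. The class
$$(\xi+\lambda W-\delta L)+\lambda(a\xi+bL-W)
=(1+\lambda a)\xi+(\lambda b-\delta)L$$
is big. Since $\xi$ is not big, $\lambda b>\delta$. That is,
$W\cdot L<(\mu/\delta)b$.
\end{proof}

\begin{proof} (Lemma \ref{product})
Consider the rational map $P\dashrightarrow P(V)$. Suppose first that it is
constant on the general fiber of $P\to X$, as happens if $a=0$. Then $V$ embeds
in $H^0(X,W)$ for a divisor $W$ with no fixed components such that $a\xi+bL-W$
is effective. Such a $W$ is nef, and so $W\cdot L\leq Cb$. Restricting
repeatedly to a general curve in $|L|$ gives
$h^0(X,W)\leq C(1+W\cdot L)^2$. This contradicts our assumption if $C_0$ is
large.

Hence the closure of the image of $P$ in $X\times P(V)$ is a threefold, whose
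generic fiber over $X$ is a geometrically integral curve. By flattening
\cite{RG}, there is a smooth blow-up $X'$ of $X$ over which its strict
transform $Y\subset X'\times P(V)$ is flat. Write $p:Y\to X'$ for the
projection, and let $N=O_{P(V)}(1)+L$. The sections in $V_1$ generate $N$ and
map $Y$ birationally onto a nondegenerate threefold in $P(V_1)$. The degree of
a nondegenerate variety exceeds its codimension, and so
\begin{equation}
\label{degree}
\dim V\leq\dim V_1\leq N^3+3\leq 4N^3.
\end{equation}

Let $W=p_*(N^2)$. This divisor class on $X'$ is nef, by the projection formula.
Also $W\cdot L=N^2\cdot L>0$ and $N^2\cdot W=W^2$. Siu's inequality
\cite[Theorem 2.2.15]{Laz} says that $N-sW$ is big for every rational $s>0$
with $3sW^2<N^3$.

Pull this big class back to a resolution of $P\dashrightarrow Y$, and push it
forward to $P$. We find that $a\xi+(b+1)L-sW_X$ is pseudoeffective, where the
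nef class $W_X$ is the pushforward of $W$ to $X$. By Lemma \ref{width},
$s\,W\cdot L\leq C(b+1)$. Therefore
$$N^3\leq 3C(b+1)\,\frac{W^2}{W\cdot L}\leq 3C(b+1)\sqrt{W^2},$$
where the second inequality is the Hodge index theorem. Together with
(\ref{degree}), this gives $W^2\geq c(\dim V)^2$.

The fourfold $Y\times_{X'}Y$ is flat over $X'$ with integral generic fiber, and
so it is integral. Let $N_1$ and $N_2$ be the two pullbacks of $N$. The sections
in $V_1\otimes V_1$ map $Y\times_{X'}Y$ birationally onto a variety of degree
$$(N_1+N_2)^4\geq 6N_1^2N_2^2=6W^2.$$
This variety is dominated by $P\times_XP$. So the span of products in the lemma
is the degree $m$ part of its homogeneous coordinate ring. For large $m$, that
has dimension at least $W^2m^4/8$.
\end{proof}

\section{Approximate subgroups}
\label{secttri}

\begin{proof} (Theorem \ref{approx})
Let $U\to X$ be the covering with group $G$. Using the diagonal actions, put
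$$Z=(U\times U)/G,\qquad Z_3=(U\times U\times U)/G.$$
These are coverings of $X^2$ and $X^3$. Let $\Delta\subset Z$ and
$\Delta_3\subset Z_3$ be the diagonals, both isomorphic to $X$. The conormal
bundle of $\Delta$ is $\Omega^1_X$. In the variables $y-x$ and $z-x$, that of
$\Delta_3$ is $\Omega^1_X\oplus\Omega^1_X$.

Fix a sufficiently ample line bundle $L$ on $X$. Apply section \ref{sectenv} to
$(Z,\Delta)$ and $(Z_3,\Delta_3)$, using the external products of $L$ as
polarizations. Write $r$ and $r_3$ for the two counting functions. The regions
$D_t$ will always be those in $Z$. Let $T_t\subset Z_3$ be the set of triples
$(x,y,z)$ such that $(x,y)$, $(x,z)$ and $(y,z)$ all lie in $D_t$.

Let $C_1=2C(2)$, with $C(2)$ as in Lemma \ref{spread}. We claim that
\begin{equation}
\label{triangles}
\vol(T_{C_1t})\geq c\,\vol(D_t)^2
\qquad\text{if $t\geq t_0$ and $D_{C_1t}\neq Z$.}
\end{equation}
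We prove this by estimating $r_3$ from below and from above.

\medskip
{\it The lower bound.} Fix an integer $j\geq j_0$. For $0\leq a<jt$, let
$$V_a\subset H^0(X,S^a\Omega^1_X\otimes L^{2j})$$
be the space of leading terms of the $L^2$ sections of $L^j\boxtimes L^j$ on $Z$
that vanish to order at least $a$ along $\Delta$. Let $I$ be the set of $a$ with
$V_a\neq 0$. Let $V=V_{a_0}$ have the largest dimension among these spaces. By
Lemmas \ref{count} and \ref{doubling},
\begin{equation}
\label{many}
|I|\dim V\geq r(j,jt)\geq cj^4\vol(D_t)\geq cj^4t.
\end{equation}
Since $|I|\leq 2jt$, we get $\dim V\geq cj^3$. We now fix $j$, independently of
$G$ and $t$, so large that $\dim V>C_0(2j)^2$. Then Lemma \ref{product} applies
to $V$. In particular $a_0>0$. Since $0\in I$, we have $|I|\geq 2$.

If $s$ and $s'$ are $L^2$ sections on $Z$, then $s(x,y)s'(x,z)$ is an $L^2$
section on $Z_3$. Indeed, $\int_U|s'(x,z)|^2\,dz$ is bounded in $x$, by the mean
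value inequality in that variable. Also, $L^2$ sections are bounded. So the
product of the following factors is an $L^2$ section on $Z_3$:
\begin{itemize}
\item $m$ sections $s(x,y)$ and $m$ sections $s'(x,z)$ with leading terms in
$V$, and $2m$ sections of $L$ on $X$, evaluated at $x$;
\item $m$ sections of $(x,y)$ with nonzero leading terms of degrees
$a_1,\ldots,a_m\in I$;
\item $m$ sections of $(x,z)$ with nonzero leading terms of degrees
$a'_1,\ldots,a'_m\in I$;
\item a section from $X^3$, not identically zero on the diagonal, chosen to bring
the power of $L$ in each variable up to $6mj$.
\end{itemize}
The leading term of this product along $\Delta_3$ has bidegree
$$\Bigl(ma_0+\sum a_i,\ ma_0+\sum a'_i\Bigr),$$
and total degree less than $4mjt$. Each of the two sums takes at least
$m(|I|-1)+1\geq m|I|/2$ values.

For each bidegree, fix the last three factors and vary the first. By Lemma
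\ref{product}, the leading terms span a space of dimension at least
$cm^4(\dim V)^2$ when $m$ is large. Leading terms of different bidegrees are
linearly independent. With (\ref{many}), this gives
\begin{equation}
\label{lower}
r_3(6mj,4mjt)\geq cm^6|I|^2(\dim V)^2\geq cm^6\vol(D_t)^2.
\end{equation}

\medskip
{\it The upper bound.} Lemma \ref{spread} gives an $\omega$-psh function
$\varphi\leq 0$ on $Z$, of order $2t$, which vanishes on the 2-neighborhood of
the complement of $D_{C_1t}$. On $Z_3$, define
$$\Phi(x,y,z)=\max\bigl(\varphi(x,y),\varphi(x,z),\varphi(y,z)\bigr).$$
This function is $\omega$-psh and nonpositive, and it has order $2t$ along
$\Delta_3$. It vanishes as soon as one of its three terms does. So it vanishes
outside a set whose 1-neighborhood lies in $T_{C_1t}$. By Lemma \ref{count}(2),
$$r_3(6mj,\,6mjt-4)\leq Cm^6\vol(T_{C_1t}).$$
For large $m$ we have $6mjt-4\geq 4mjt$. Comparing with (\ref{lower}) proves
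(\ref{triangles}).

\medskip
{\it Passing to the group.} Let $F\subset U$ be a measurable fundamental domain
whose diameter is bounded independently of $G$. For example, take the image of a
fixed relatively compact fundamental domain in the universal cover. The sets
$F\times gF$, for $g\in G$, partition $Z$ into pieces of equal volume. Let $A$
be the set of $g$ such that $F\times gF$ meets $D_{C_1t}$. By Lemmas
\ref{spread} and \ref{doubling},
$$c\vol(D_t)\leq |A|\leq C\vol(D_t).$$
If $F\times gF\times hF$ meets $T_{C_1t}$, then $g$, $h$ and $g^{-1}h$ all belong
to $A$. So (\ref{triangles}) says that
$$\#\{(g,h)\in A\times A:\ g^{-1}h\in A\}\geq c|A|^2.$$
By the Cauchy--Schwarz inequality, the equation $g^{-1}h=g'^{-1}h'$ has at least
$c^2|A|^3$ solutions in $A^4$. Tao's noncommutative Balog--Szemer\'edi--Gowers
theorem \cite[Theorem 5.4]{Tao} says that in this situation $G$ contains a
$C$-approximate subgroup $H$ with $C^{-1}|A|\leq |H|\leq C|A|$, where $C$ depends
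only on $c$.

It remains to see that all sizes occur. Let $t$ run through the numbers $2^it_0$
with $i\geq 0$ and $D_{C_1t}\neq Z$. The first of the volumes $\vol(D_t)$ is
bounded independently of $G$, and consecutive ones have bounded ratio, by Lemma
\ref{doubling}. If $G$ is infinite, then every $i$ occurs, and the volumes tend
to infinity. If $G$ is finite, then the last $t$ has $D_{2C_1t}=Z$, and so
$\vol(D_t)\geq c|G|$ by the same lemma. If there is no such $t$, then
$Z=D_{C_1t_0}$ has bounded volume, so that $|G|$ is bounded. For bounded values
of $N$, we can take the trivial subgroup.
\end{proof}

\section{Simple quotients and torsion quotients}

\begin{proof} (Theorem \ref{main})
We may replace $X$ by a finite \'etale covering. Indeed, the norm of a nonzero
symmetric differential is another one, and bigness is unchanged by finite
pullback. So assume that $\pi_1X$ itself satisfies (a) or (b). In particular,
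$\pi_1X$ is infinite.

If $X$ is not of general type, then the classification of K\"ahler surfaces
shows that some finite \'etale covering has positive first Betti number
\cite{BHPV, FM}. That covering has a nonzero holomorphic 1-form. If $\pi_1X$ has
cyclic quotients of arbitrarily large prime order, then $b_1(X)>0$, with the same
conclusion. So assume that $X$ is of general type, hence projective, and that the
quotients in case (a) are nonabelian. Suppose that $\Omega^1_X$ is not big, and
let $K$ be the constant of Theorem \ref{approx}.

In case (a), let $G$ be a nonabelian finite simple quotient with $|G|\geq 2K^3$.
Taking $N=|G|/2K^3$, we get a $K$-approximate subgroup $H$ with
$$\frac{|G|}{2K^4}\leq |H|\leq\frac{|G|}{2K^2}.$$
Then $|H^3|\leq K^2|H|<|G|$. Let $\ell$ be the least dimension of a nontrivial
complex representation of $G$. By a theorem of Gowers, in the form given by
Nikolov and Pyber, every subset $H$ of $G$ with $|H|>|G|/\ell^{1/3}$ satisfies
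$H^3=G$ \cite{Gowers}, \cite[Corollary 1]{NP}. Therefore $\ell\leq 8K^{12}$.
Jordan's theorem on finite linear groups now bounds $|G|$ in terms of $K$. This
contradicts (a).

In case (b), let $G$ be the given quotient. Breuillard, Green and Tao proved that
a $K$-approximate subgroup of any group is covered by a number of cosets, bounded
in terms of $K$, of a finitely generated subgroup that is finite-by-nilpotent
\cite[Theorem 1.6]{BGT}. In a torsion group, such a subgroup is finite. So the
$K$-approximate subgroups of $G$ have bounded size. Since $G$ is infinite, this
contradicts Theorem \ref{approx}.
\end{proof}

\section{Varieties of any dimension}

\begin{proof} (Theorem \ref{growth})
Let $G=\pi_1X$, and let $U$ be the universal cover. Choose a point $o\in U$ which
lies on no compact subvariety of positive dimension. In particular, $G$ is
infinite. Apply section \ref{sectenv} to $(U,\{o\})$, and call the resulting
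regions $B_t$.

We first show that $\vol(B_t)\geq ct^n$ for large $t$. The $L^2$ sections of $L$
that vanish to order at least $k+n$ at $o$ form a subspace of finite codimension.
Every $L^2$ section tends to zero at infinity. So, by (H2), the Bergman function
of this subspace is positive outside a compact set. Its zero set is therefore a
compact analytic set, of which $o$ is an isolated point.

Apply (H1), with the logarithm of this Bergman function as weight, to a local
section cut off in a small ball around $o$. This shows that the $L^2$ sections of
$L^2$ realize all jets of order less than $k$ at $o$. Hence $r(j,k)\geq ck^n$ for
all $j\geq 2$. Lemmas \ref{spread} and \ref{count}(2) now give
$\vol(B_t)\geq ct^n$.

Next we bound the volume of the image of $B_t\times B_t$ in $Z=(U\times U)/G$.
Let $s$ be a section of $L^j\boxtimes L^j$ on $Z$, of norm 1, that vanishes to
order at least $3jt$ along the diagonal. Let $x,y\in B_t$. Choose a section
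$\sigma$ of $L^j$ on $U$ of norm 1 with $|\sigma(x)|^2\geq cj^n$. Then
$$f(x',y')=\sigma(x')s(x',y')$$
is a section of $L^{2j}\boxtimes L^j$ on $U\times U$, with $\|f\|^2\leq Cj^n$ by
the mean value inequality in $x'$.

The section $f$ vanishes to order at least $3jt$ at $(o,o)$. So it is an
orthogonal sum $f_1+f_2$, where $f_1$ vanishes to order at least $2jt$ along
$\{o\}\times U$, and $f_2$ vanishes to order at least $jt$ along $U\times\{o\}$.
By (\ref{small}) and (H2), we get $|f(x,y)|^2\leq Cj^{3n}e^{-j}$. Hence
$$|s(x,y)|^2\leq Cj^{2n}e^{-j}.$$
Fix a large $j$. As in the proof of Lemma \ref{count}(1), the image of
$B_t\times B_t$ in $Z$ has volume at most a constant times the codimension of the
space of such sections $s$. By (\ref{leading}) and our hypothesis, that
codimension is at most
$$\sum_{a<3jt}h^0(X,S^a\Omega^1_X\otimes L^{2j})=O(t^n).$$

Let $F$ be a relatively compact fundamental domain in $U$, and let
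$A_t=\{g:\ gF\subset B_t\}$. By Lemma \ref{spread}, we have $|A_t|\geq ct^n$ for
large $t$, and the sets $A_t$ exhaust $G$. The volume bound gives
$$|A_t^{-1}A_t|\leq Ct^n\leq C|A_t|.$$
By \cite[Corollary 1.7]{BGT}, a finite set with this property is covered by at
most $q$ cosets of a virtually nilpotent subgroup, where $q$ depends only on $C$.
For large $t$, the set $A_t$ contains the ball of radius $q$ in a word metric on
$G$. That ball meets more than $q$ cosets of any subgroup of infinite index. So
$G$ is virtually nilpotent.

Since $G$ is infinite, it has a subgroup of finite index with infinite
abelianization. The corresponding covering of $X$ carries a nonzero holomorphic
1-form, whose norm is a nonzero symmetric differential on $X$.
\end{proof}

\end{document}
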